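\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\parindent 0pc
\parskip 6pt

\title[Singular solutions with many singular points]{Existence and exact multiplicity of singular solutions to the critical equation with many singular points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study positive solutions to the Sobolev critical equation on $\mathbb S^n$, $n\ge3$, with many isolated singularities of prescribed necksizes. All of them are governed by a semilinear equation with a singular nonlinearity. This gives a sharp threshold for existence and, when the limit equation is nondegenerate, the exact number of solutions. For many equidistributed points with equal necksizes there are exactly two solutions below an explicit threshold and none above it.
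\end{abstract}

\maketitle

\section{Introduction}

This paper is about two questions on singular solutions to the critical equation: which singularities can be prescribed, and how many solutions have them. Let $n\ge 3$ and
\[
a=\frac{n-2}{2},\qquad p=2^*-1=\frac{n+2}{n-2},\qquad L=-\Delta_{\Sn}+\frac{n(n-2)}4 .
\]
For a nonempty finite set $\Gamma\subset\Sn$ we consider
\begin{equation}\label{problem}
\begin{cases}
Lu=u^{p},\quad u>0 & \text{in }\Sn\setminus\Gamma,\\
u \text{ has a non-removable singularity} & \text{at each point of }\Gamma .
\end{cases}
\end{equation}
In stereographic coordinates the equation is $-\Delta u=u^{2^*-1}$. Its solutions correspond to the complete conformal metrics $u^{2/a}g_{\Sn}$ on $\Sn\setminus\Gamma$ with scalar curvature $R_0=\frac{4(n-1)}{n-2}$.

By \cite{CGS}, near each $q\in\Gamma$ the solution is asymptotic to a \emph{Fowler solution} $U(x)=|x|^{-a}v(-\log|x|)$, where $v$ is a positive periodic or constant solution of $v''=a^2v-v^p$. The number $\eps=\min v$ is the \emph{necksize}. It lies in $(0,\bar\eps]$, where $\bar\eps=a^a$ corresponds to the cylinder. Prescribing $\eps$ is equivalent to prescribing the \emph{Pohozaev invariant}
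\begin{equation}\label{poho}
P=\frac{\sigma}{a}\Big(\frac{a^2}{2}v^2-\frac{v^{p+1}}{p+1}-\frac{(v')^2}{2}\Big)=\frac{a\sigma}{2}\,\eps^2-\frac{\sigma}{n}\,\eps^{p+1},\qquad \sigma=|\mathbb S^{n-1}| .
\end{equation}
We collect the data in the measure $\sum_{q\in\Gamma}P_q\delta_q$. For a positive measure $\nu$ with finite support, $\cS(\nu)$ is the set of \emph{all} solutions to \eqref{problem} whose measure is $\nu$. We let the number of singular points tend to infinity under the following condition.

\begin{defn}[$h_\mu$]\label{hmu}
A sequence of positive measures $\mu_j$ with finite supports $\Gamma_j$ satisfies $(h_\mu)$ if $\max_q\mu_j(\{q\})\to0$, $\mu_j$ converges weakly to a measure $\mu\neq0$, and there are $K>0$ and $\theta>n-2$ such that
\[
\mu_j(B)\le Kr^{\theta}
\]
for every $j$ and every ball $B$ of radius $r$ containing at least two points of $\Gamma_j$.
\end{defn}

For instance, one can put masses of order $1/N$ at $N$ evenly spaced points of an open set, or of a hypersurface. We shall see that $\cS(\mu_j)$ is governed by the equation
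\begin{equation}\label{limit}
Lu=u^{p}+\frac{\mu}{u}\qquad\text{in }\Sn .
\end{equation}
Solutions and supersolutions of \eqref{limit} are positive continuous functions satisfying it in the sense of distributions. A solution is \emph{nondegenerate} if $L\psi=pu^{p-1}\psi-u^{-2}\psi\mu$ has no continuous solution $\psi\not\equiv 0$. We set
\[
\tau^*(\mu)=\sup\{\tau>0:\ Lu=u^p+\tau\mu/u\ \text{ has a supersolution}\}.
\]

\begin{rem}
For the metric $g=u^{2/a}g_{\Sn}$, equation \eqref{limit} reads $(R_g/R_0-1)\,dV_g=\mu$. In the limit, the necksizes become an excess of scalar curvature.
\end{rem}

Our main result is the following.

\begin{thm}\label{main}
Let $n\ge3$ and let $\mu_j$ satisfy $(h_\mu)$. Then $0<\tau^*(\mu)<\infty$, and the following hold.
\begin{itemize}
\item[(i)] If $u_j\in\cS(\mu_j)$ for infinitely many $j$, then a subsequence of $u_j$ converges in $L^1(\Sn)$ to a solution of \eqref{limit}.
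\item[(ii)] For all large $j$, the set $\cS(\mu_j)$ is empty if $\tau^*(\mu)<1$, and has at least two elements if $\tau^*(\mu)>1$.
\item[(iii)] Each nondegenerate solution of \eqref{limit} is the $L^1$ limit of solutions $u_j\in\cS(\mu_j)$. If all solutions of \eqref{limit} are nondegenerate, then their number is finite, and equals the number of elements of $\cS(\mu_j)$ for all large $j$.
\end{itemize}
\end{thm}

No symmetry of $\Gamma_j$ and no bound on the solutions is assumed.

Solutions to \eqref{problem} were classified in \cite{CGS} when $\Gamma$ has at most two points. The starting point of this work is the paper \cite{EFS} of Esposito, Farina and Sciunzi. They prove reflection symmetry for singular sets of zero capacity lying in a hyperplane (see also \cite{CL,DY}), and they also treat singular nonlinearities. Theorem \ref{main} shows that a large singular set itself produces such a nonlinearity.

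Existence for every finite $\Gamma$ with at least two points is due to Schoen \cite{S1}. Other solutions were built in \cite{MPU2}, and by Mazzeo and Pacard \cite{MP}, whose small necksizes satisfy a relation that is a discrete form of $Lu=\mu/u$. Recently Li and Zhang \cite{LZ} inserted arbitrarily many singular points of small total mass into a nondegenerate solution, under a packing condition. For fixed $\Gamma$, compactness was studied in \cite{Po} and the local structure of the set of solutions in \cite{MPU1,KMPS}. To our knowledge, for more than two points neither a sharp existence threshold for the necksizes nor a count of all the solutions is in the literature. Theorem \ref{main} is not perturbative, since $\mu$ need not be small. The extra term in \eqref{limit} is analogous to the ``strange term'' of Cioranescu and Murat \cite{CM}, and alternatives like (ii) are known for the Lichnerowicz equation \cite{Pr}.

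In the equidistributed case everything is explicit.

\begin{thm}\label{main2}
Let $\Gamma_N\subset\Sn$ consist of $N$ points at mutual distance at least $cN^{-1/n}$, for a fixed $c>0$, and let these sets become uniformly distributed as $N\to\infty$. Let $\eps_N\in(0,\bar\eps]$ satisfy $N(\eps_N/\bar\eps)^2\to\ell\in(0,\infty]$, and put
\[
\ell^*=\frac{2\,|\mathbb S^n|}{|\mathbb S^{n-1}|}.
\]
For all large $N$, the number of solutions to \eqref{problem} with singular set $\Gamma_N$ and all necksizes equal to $\eps_N$ is exactly two if $\ell<\ell^*$, and zero if $\ell>\ell^*$.
\end{thm}

In dimension three, $\ell^*=\pi$.

Korevaar, Mazzeo, Pacard and Schoen \cite{KMPS} asked whether a solution is determined by its singular set and its refined asymptotics, that is, by the pairs $(U,b)$ in \eqref{kmps} below. Under $(h_\mu)$ the answer is yes.

\begin{thm}\label{main3}
Let $\mu_j$ satisfy $(h_\mu)$. For all large $j$, two elements of $\cS(\mu_j)$ with the same pair $(U,b)$ at every point of $\Gamma_j$ coincide.
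\end{thm}

We can also identify all the limits of singular solutions.

\begin{cor}\label{dense}
A function $u\ge0$ is an $L^1(\Sn)$ limit of solutions to \eqref{problem}, with varying finite sets $\Gamma$, if and only if $u\in L^p(\Sn)$ and $Lu\ge u^p$ in the sense of distributions.
\end{cor}

These results are asymptotic in the number of singular points. They do not cover the borderline case $\tau^*(\mu)=1$, and they do not settle the same questions for an arbitrary fixed $\Gamma$.

\section{Notations and preliminary results}\label{prelim}

Let $\Phi(r)=r^{2-n}/((n-2)\sigma)$. The Green function of $L$ is $G(x,y)=\Phi(|x-y|)$, with the chordal distance, and $G\nu$ denotes the potential of a measure $\nu$. By $B_r$ we mean the ball of $\R^n$ of radius $r$ centred at $0$. In this section constants depend only on $n$, unless otherwise stated.

For $q\in\Sn$ let $\pi_q:\R^n\to\Sn\setminus\{-q\}$ be a stereographic chart with $\pi_q(0)=q$ and $\pi_q^*g_{\Sn}=\zeta^{2/a}|dx|^2$, where $\zeta=(1+|x|^2/4)^{-a}$. We write $u^q=\zeta\cdot(u\circ\pi_q)$. If $Lu=u^p$, then $-\Delta u^q=(u^q)^p$. For a Fowler solution $U$ and $b\in\R^n$, the function
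\[
U_b(x)=D^{-a}\,U\big(|x|D^{-1/2}\big),\qquad D=1-2b\cdot x+|b|^2|x|^2,
\]
solves the same equation. By \cite[Theorem 1]{KMPS}, if $u$ solves \eqref{problem} and $q\in\Gamma$, there are a Fowler solution $U$, a vector $b$ and $\alpha>1$ such that
\begin{equation}\label{kmps}
u^q(x)=U_b(x)+O(|x|^{\alpha-a})\qquad\text{as }x\to0 .
\end{equation}
The constant here depends on $u$. In particular $u$ is a distributional solution on $\Sn$. Hence $u=G(u^p)$, and $u=\Phi*u^p$ in every stereographic chart.

Let $U$ be a Fowler solution and $t=-\log r$. Since $P>0$, \eqref{poho} gives
\begin{equation}\label{basic}
|v'|<av,\qquad pv^{p-1}<(a+1)(a+2).
\end{equation}
Thus $U(r)$ decreases, $r^{n-2}U(r)$ increases, and
\begin{equation}\label{Ub}
|\nabla_b\log U_b(x)|\le C|x|\qquad\text{if }|b||x|\le1/4 .
\end{equation}
The mass $m(r)=\int_{B_r}U^p=\sigma r^a(av+v')$ satisfies, by \eqref{poho},
\begin{equation}\label{mass}
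m\,(U-m\Phi)=P+|B_r|\,U^{p+1},\qquad m\Phi=\frac{U}{2}\Big(1+\frac{v'}{av}\Big).
\end{equation}
The first identity is the origin of the term $\mu/u$.

\begin{lem}\label{fowler}
Let $P$ be small and let $t_0$ be a maximum point of $v$. Between the two adjacent minimum points we have $v(t)\le Ce^{-a|t-t_0|}$. Moreover
\begin{equation}\label{average}
\int_s^t v^{p-1}\le C+o(1)(t-s)\qquad\text{for all }s<t,
\end{equation}
where $o(1)\to0$ as $P\to0$.
\end{lem}

\begin{proof}
As $P\to0$, $v(t_0+\cdot)$ converges to the homoclinic orbit. So $v$ descends from its maximum to $\bar\eps/2$ in bounded time. By \eqref{poho}, $(v')^2\ge(v^2-\eps^2)(a^2-v^{p-1})$. The time needed to descend further to the level $v$ is therefore at most
\[
\int_v^{\bar\eps/2}\frac{a^{-1}+Cz^{p-1}}{\sqrt{z^2-\eps^2}}\,dz\le\frac1a\log\frac1v+C .
\]
This is the first claim, and it bounds the integral of $v^{p-1}$ over a period. The period tends to infinity by \eqref{basic}, and \eqref{average} follows.
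\end{proof}

Fix $\beta=3/2$ and put $\|w\|_s=\sup_{B_1}|x|^{-s}|w|$. Let $\Pi$ be the projection onto spherical harmonics of degree at least two. Estimates like the next one go back to \cite{MP}. We include a short proof.

\begin{lem}\label{linear}
There is $P_0>0$ with the following property. Let $U$ be a Fowler solution with $P\le P_0$, and let $V=pU^{p-1}$. If $\|f\|_{\beta-2}<\infty$ and $g\in C(\partial B_1)$, there is exactly one $w\in C(\overline B_1)$ with $\|w\|_\beta<\infty$ and
\[
-\Delta w-Vw=f\ \text{ in }B_1\setminus\{0\},\qquad \Pi w=\Pi g\ \text{ on }\partial B_1 .
\]
It satisfies $\|w\|_\beta\le C(\|f\|_{\beta-2}+\|\Pi g\|_\infty)$.

Furthermore, let $1<\alpha\le\alpha'\le a+\beta$. If $w=O(|x|^{\alpha-a})$ and $\Delta w+Vw=O(|x|^{\alpha'-a-2})$ near $0$, then $w=O(|x|^{\alpha'-a})$, with a constant that need not be uniform.
\end{lem}

\begin{proof}
The harmonic extension of $\Pi g$ is bounded by $C\|\Pi g\|_\infty|x|^2$. Subtracting it, we may assume $g=0$. Put $\hat w=|x|^aw$, $\hat f=|x|^{a+2}f$ and $\hat V=pv^{p-1}$. On harmonics of degree $k$ the equation becomes
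\[
-\hat w_{tt}+\big((a+k)^2-\hat V\big)\hat w=\hat f,\qquad t>0 .
\]
Let $k\in\{0,1\}$. For a homogeneous solution $\psi$, the quantity $E=((a+k)^2\psi^2+\psi_t^2)^{1/2}$ satisfies $|E'|\le(a+k+C\hat V)E$. By \eqref{average}, the kernel of the variation of constants formula is bounded by $Ce^{(a+5/4)|t-s|}$ if $P_0$ is small. Integrating from $+\infty$, we get a solution bounded by $C\|f\|_{\beta-2}e^{-(a+\beta)t}$. For $k=0$ the homogeneous equation has the periodic solution $v'$, and for $k=1$ it has the solutions $e^{\mp t}(av\mp v')$. The Floquet exponents are thus $0$ and $\pm1$. So no nontrivial homogeneous solution is $O(e^{-\alpha t})$ with $\alpha>1$, and the kernel is also bounded by $C(P)e^{|t-s|}$.

On degrees $k\ge2$ the operator is coercive, because $Q:=(a+2)^2-\hat V\ge a+2$ by \eqref{basic}. Hence there is a unique decaying solution vanishing at $t=0$. Its norm $N(t)$ in $L^2(\mathbb S^{n-1})$ satisfies $-N''+QN\le\|\hat f(t)\|_{L^2}$ weakly. Let $\psi>0$ solve $\psi''=Q\psi$ and decay at $+\infty$. Then $\chi=-\psi'/\psi$ lies in $[\sqrt{a+2},a+2]$, and
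\[
(a+2)(a+2-\chi)\le(a+2)^2-\chi^2=\hat V-\chi' .
\]
We integrate, use \eqref{average}, and argue in the same way at $-\infty$. It follows that the Green function of $-\partial_t^2+Q$ on $\R$ is at most $Ce^{-(a+7/4)|t-s|}$. The maximum principle gives $N(t)\le C\|f\|_{\beta-2}e^{-(a+\beta)t}$, and local elliptic estimates make this bound pointwise.

For the last claim, rescale to a small ball. The same construction works with $\alpha'$ in place of $a+\beta$, with constants depending on $P$. The solution it produces is $w$, by the uniqueness just proved.
\end{proof}

By scaling and absorption, there is $\delta_0>0$ such that, if $w=O(|x|^\beta)$ solves $-\Delta w=Ww$ in $\overline B_\rho\setminus\{0\}$ and $|W-V|\le\delta_0|x|^{-2}$, then
\begin{equation}\label{perturbed}
|w(x)|\le C\,(|x|/\rho)^\beta\operatorname*{osc}_{\partial B_\rho}w\qquad\text{in }B_\rho .
\end{equation}

We now solve the Dirichlet problem with a prescribed Pohozaev invariant.

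\begin{lem}\label{inner}
There are $\eta_0,\eta_1>0$ with the following property. Let $0<\eta\le\eta_0$, $c>0$, $P>0$ and $g\in C(\partial B_1)$ satisfy
\begin{equation}\label{small}
c^{p+1}\le\eta P,\qquad P\le\eta c^2,\qquad\|g-c\|_\infty\le\eta c .
\end{equation}
Then $-\Delta u=u^p$ in $B_1\setminus\{0\}$, $u=g$ on $\partial B_1$, has exactly one solution $u[g]=U_b+w$ such that $U$ has invariant $P$ and
\begin{equation}\label{class}
v'(0)<0,\qquad |U(1)-c|+c|b|+\|w\|_\beta\le\eta_1c .
\end{equation}
It does not depend on the choice of $c$, and it is continuous in $L^p(B_1)$ with respect to $(P,g)$. Moreover $u[g]\le2c$ for $|x|\ge1/2$, and
\begin{equation}\label{inner1}
\int_{B_1}u[g]^p=\frac Pc\,(1+O(\eta)).
\end{equation}
If $g_1,g_2$ satisfy \eqref{small} and $u_i=u[g_i]$, then, for every $d\in\R$,
\begin{gather}
|u_1^p-u_2^p|\le Cc^{-1}\|g_1-g_2\|_\infty\,u_1^p,\label{inner2}\\
\Big|\int_{B_1}(u_1^p-u_2^p)+\frac{P}{c^2}\,d\Big|\le C\frac P{c^2}\big(\eta|d|+\|g_1-g_2-d\|_\infty\big).\label{inner3}
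\end{gather}
\end{lem}

\begin{proof}
By \eqref{small}, $c^{p-1}\le\eta^2$ and $P\le P_0$. For $|A-c|\le c/4$ let $U^A$ be the Fowler solution with invariant $P$, $v(0)=A$ and $v'(0)<0$. By \eqref{poho}, $v'(0)=-aA(1+O(\eta))$. The corresponding functions $v$ are translates of one another, so $|\partial_A\log U^A_b|\le C/c$. By \eqref{mass}, the mass $M(A)$ of $U^A$ in $B_1$ satisfies
\begin{equation}\label{MA}
M(A)=\frac PA(1+O(\eta)),\qquad M'(A)=-\frac P{A^2}(1+O(\eta)).
\end{equation}
Since $\partial_rU^A(1)=-M(A)/\sigma$, the radial equation gives $\partial_rU^A=O(\eta c)$ and $\partial_AU^A=1+O(\eta)$ for $1/2\le r\le2$.

Give $z=(A-c,b,w)$ the norm $|A-c|+c|b|+\|w\|_\beta$, and put $V=p(U^c)^{p-1}$. Define
\begin{align*}
N(z)&=(U^A_b+w)^p-(U^A_b)^p-Vw&&\text{in }B_1,\\
E(z)&=U^A_b-A-(n-2)c\,b\cdot x&&\text{on }\partial B_1.
\end{align*}
Both vanish at $z=0$. On $\{\|z\|\le\delta c\}$ with $\delta$ small, we have $U^A_b+w=U^c(1+O(\delta))$, by \eqref{Ub} and $U^c\ge c$. Hence, on this set, $N$ and $E$ are Lipschitz with constant $C(\delta+\eta)$ for the norms $\|\cdot\|_{\beta-2}$ and $\|\cdot\|_\infty$. By Lemma \ref{linear}, the operator
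\[
\Lambda z=\big(-\Delta w-Vw,\ (w+A-c+(n-2)c\,b\cdot x)|_{\partial B_1}\big)
\]
has an inverse of norm at most $C$. Our problem is
\[
z=\Lambda^{-1}(N(z),\,g-c-E(z)).
\]
The right-hand side is a contraction of $\{\|z\|\le\eta_1c\}$ if we take $\eta_1$ small and then $\eta_0$ small. The fixed point satisfies $\|z\|\le C\eta c$. So $u[g]=U^c(1+O(\eta))$, which gives the pointwise bound and \eqref{inner1}. Independence of $c$ follows from uniqueness. So does continuity: along a convergent sequence of data the solutions subconverge to a solution in the class \eqref{class}, and they are dominated by $C|x|^{-a}$.

Since $\Lambda^{-1}(0,d)=(d,0,0)$, the fixed points for $g_1$ and $g_2$ satisfy
\[
\|z_1-z_2-(d,0,0)\|\le Ce,\qquad e:=\eta|d|+\|g_1-g_2-d\|_\infty .
\]
As $|v''|\le Cv$, we have $\partial_AU^A_b=\partial_AU^A|_{A=c}+O(\eta U^c/c)$ when $\|z\|\le C\eta c$. Therefore
\[
u_1^p-u_2^p=d\,\partial_A(U^A)^p|_{A=c}+O\big(e\,(U^c)^p/c\big).
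\]
Taking $d=0$ gives \eqref{inner2}. Integrating and using \eqref{MA} gives \eqref{inner3}.
\end{proof}

The next identity is the tool for our a priori estimates. It applies to balls that contain singular points, where spheres cannot be moved. Combining convexity with a first eigenfunction is an idea familiar from \cite{Pa}. The last assertion is known, see \cite{S2}. For $s,t\ge0$ put
\[
\cR(s,t)=s^p-t^p-pt^{p-1}(s-t)\ge0 .
\]

\begin{lem}\label{reflect}
Let $u$ solve \eqref{problem}, written in a stereographic chart. Let $B\subset\R^n$ be a ball and $u^*$ the Kelvin transform of $u$ in $\partial B$. If $0\le\hat u\in L^\infty(B)$, and $\psi\in H^1_0(B)$ is a positive solution of $-\Delta\psi=p\hat u^{p-1}\psi$, then
\begin{equation}\label{identity}
\int_B\psi\,\cR(u^*,\hat u)=\int_B\psi\,\cR(u,\hat u).
\end{equation}
If $\overline B$ contains no singular point, then $u\le u^*$ in $B$.
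\end{lem}

\begin{proof}
Split $u=\Phi*u^p$ into integrals over $B$ and its complement, and invert the second one. This shows that $u^*-u$ is the Green potential in $B$ of $(u^*)^p-u^p\in L^1(B)$. By Fubini's theorem,
\[
\int_Bp\hat u^{p-1}\psi\,(u^*-u)=\int_B\psi\,\big((u^*)^p-u^p\big),
\]
which is \eqref{identity}.

Suppose that $\overline B$ contains no singular point. The first Dirichlet eigenvalue of $-\Delta-pu^{p-1}$ is positive on small concentric balls. It cannot vanish on a concentric ball $B'\subseteq B$: otherwise \eqref{identity} on $B'$, with $\hat u=u$, gives $u^*=u$, whereas $u^*$ is unbounded in $B'$. So it is positive on $B$. By convexity, $-\Delta(u^*-u)\ge pu^{p-1}(u^*-u)$. We test with the negative part of $u^*-u$, which vanishes near the singularities of $u^*$, and find that it is zero.
\end{proof}

We can now make \eqref{kmps} uniform.

\begin{lem}\label{structure}
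Let $u$ solve \eqref{problem} and let $q$ be the only point of $\Gamma$ in $\pi_q(B_h)$. Then $|b|\le1/h$ in \eqref{kmps}, and for $0<|x|=|x'|\le h/4$,
\begin{equation}\label{harnack}
|\nabla u^q(x)|\le C\frac{u^q(x)}{|x|},\qquad u^q(x)\le\Big(1+C\frac{|x|}h\Big)u^q(x').
\end{equation}
There is $\kappa_0\in(0,1/4)$ such that, if $P_q\le P_0$ and $0<|x|\le\rho\le\kappa_0h$, then
\begin{equation}\label{struct}
|u^q-U_b|\le C\frac\rho h\,U(\rho)\Big(\frac{|x|}\rho\Big)^\beta,\qquad |u^q-U|\le C\frac{|x|}h\,U .
\end{equation}
\end{lem}

\begin{proof}
Write $u$ for $u^q$. Take any ball of radius $r=|x|/3$ having $x$ on its boundary, with outer normal $e$ at $x$. Differentiating $u\le u^*$ at $x$ gives $\partial_eu\ge-au/r$. As $e$ is arbitrary, the gradient bound follows.

The finite singular points of $\tilde u(y)=|y|^{2-n}u(y/|y|^2)$ lie in $\{|y|\le1/h\}$. Let $|e|=1$ and $\lambda>1/h$, and let $y_\lambda$ be the reflection of $y$ in $\{y\cdot e=\lambda\}$. Exhausting a half-space by balls, we get
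\begin{equation}\label{planes}
\tilde u(y)\le\tilde u(y_\lambda)\qquad\text{if }y\cdot e>\lambda .
\end{equation}
So $\partial_e\tilde u(y)\le0$ whenever $y\cdot e=2/h$. For $|y|\ge4/h$, the derivatives of $\tilde u$ orthogonal to $y$ are thus at most $C|\nabla\tilde u|/(h|y|)\le C\tilde u/(h|y|^2)$. Integrating on spheres completes \eqref{harnack}.

By \eqref{kmps}, $\tilde u(y)=\tilde U(|y-b|)(1+O(|y|^{-\alpha}))$, where $\tilde U$ is a Fowler solution. By periodicity, $r\tilde U'/\tilde U$ is bounded above by a negative constant. If $|b|>1/h$, take $e=b/|b|$, $1/h<\lambda<|b|$ and $y=se$ with $s$ large. Then $|y_\lambda-b|=|y-b|+2(|b|-\lambda)$. Since $\alpha>1$, this contradicts \eqref{planes} as $s\to\infty$.

Now let $P_q\le P_0$. The function $w=u-U_b$ solves $-\Delta w=Ww$, where
\[
|W-V|\le C\big(|x|/h+|w|/U\big)|x|^{-2}
\]
as long as the bracket is small. Near $0$ this is $O(|x|^{-1})$. Finitely many applications of the last part of Lemma \ref{linear} give $w=O(|x|^\beta)$.

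Fix a small $\delta>0$. Suppose that $|w|\le\delta U$ in $B_\rho$ for some $\rho\le\kappa_0h$, as is the case for small $\rho$. By \eqref{harnack} and \eqref{Ub}, the oscillation of $w$ on $\partial B_\rho$ is at most $C(\rho/h)U(\rho)$. So \eqref{perturbed} gives the first bound in \eqref{struct}. Since $U$ decreases, that bound implies $|w|\le\delta U/2$ in $B_\rho$, if $\kappa_0$ is small. By continuity it holds for all $\rho\le\kappa_0h$. The second bound follows by taking $\rho=|x|$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

Fix $\kappa\in(0,\kappa_0]$, small depending only on $n$. Suppose that radii $h_q\le1$, $q\in\Gamma$, are given and that the sets $\pi_q(B_{h_q})$ are disjoint. We put
\[
\rho_q=\kappa h_q,\qquad \mathcal B_q=\pi_q(B_{\rho_q}),\qquad\tilde\mu=\sum_{q\in\Gamma}P_q\,\omega_q,
\]
where $\omega_q$ is the uniform probability measure on $\partial\mathcal B_q$. We begin with an inequality valid for all necksizes.

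\begin{lem}\label{lower}
Every solution to \eqref{problem} satisfies $\inf u\le C$ and
\[
\Big(\sum_qP_q\Big)^2\le C\,(\inf u)^2\,\|G\tilde\mu\|_\infty,\qquad C=C(n).
\]
\end{lem}

\begin{proof}
Let $\bar u_q=\int u\,d\omega_q$ and $m_q=\int_{\mathcal B_q}u^p$. We claim that $P_q\le C\bar u_qm_q$. If $P_q\le P_0$, this follows from \eqref{mass} and \eqref{struct}. In general, with $\hat u=|x|^au^q$, the Pohozaev integral
\[
\frac1a\int_{\mathbb S^{n-1}}\Big(\frac{a^2}2\hat u^2+\frac12|\nabla_{\mathbb S^{n-1}}\hat u|^2-\frac12\hat u_t^2-\frac{\hat u^{p+1}}{p+1}\Big)
\]
does not depend on $t$, and equals $P_q$ by \eqref{kmps}. So $P_q\le C(\rho_q^a\bar u_q)^2$ by \eqref{harnack}. If $P_q>P_0$ we get $\bar u_qm_q\ge c(\rho_q^a\bar u_q)^{p+1}\ge c$, and the claim follows because $P_q\le C$.

Put $m=\int u^p$. By the Cauchy--Schwarz inequality,
\[
\Big(\sum P_q\Big)^2\le\sum\frac{P_q}{\bar u_q}\ \sum P_q\bar u_q\le Cm\int u^p\,G\tilde\mu\le Cm^2\|G\tilde\mu\|_\infty .
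\]
Also $u=G(u^p)\ge cm$. This proves the inequality, and gives $\inf u\ge c(\inf u)^p$.
\end{proof}

From now on $\mu_j$ satisfies $(h_\mu)$. Decreasing $\theta$ and increasing $K$, we may assume $n-2<\theta<n-1$. Note that $\mu(B)\le Kr^\theta$ for every ball of radius $r$. We fix $T\ge1$ and consider the data $P_q=\tau\mu_j(\{q\})$ with $1\le\tau\le T$. Constants may depend on $n,K,\theta,\mu,T$, and $j$ is always large.

Choose $h_q=\frac14(\mu_j(\{q\})/K)^{1/\theta}$. By $(h_\mu)$, distinct points $q,q'\in\Gamma_j$ are at distance at least $4\max\{h_q,h_{q'}\}$. Moreover
\begin{equation}\label{radii}
C^{-1}\rho_q^\theta\le P_q\le C\rho_q^\theta,\qquad\max_q\rho_q\to0,\qquad\sum_q|\mathcal B_q|\to0 .
\end{equation}
Given a ball of radius $r$, consider the points $q$ for which $\overline{\mathcal B}_q$ meets it. By the separation and by $(h_\mu)$,
\begin{equation}\label{count}
\text{at most one has }\rho_q>r,\ \text{ and the others satisfy }\sum P_q\le Cr^\theta .
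\end{equation}
The exceptional sphere gives the ball a $\tilde\mu$-mass of at most $C\rho_q^\theta(r/\rho_q)^{n-1}\le Cr^\theta$. So $\tilde\mu(B)\le Cr^\theta$ for every ball of radius $r$.

Let $2\gamma=\theta-n+2\in(0,1)$ and $X=C^\gamma(\Sn)$. We use the following standard fact.
\begin{itemize}
\item[(M)] If signed measures $\nu_j$ satisfy $|\nu_j|(B)\le Cr^\theta$ for all balls of radius $r$, then $G\nu_j$ is bounded in $C^{2\gamma}(\Sn)$. If also $\nu_j\rightharpoonup\nu$, then $G\nu_j\to G\nu$ in $X$.
\end{itemize}
In particular, for all $x\in\Sn$,
\begin{equation}\label{sum}
\sum_{q:\,x\notin\mathcal B_q}P_q\,G(x,q)\le C\,G\tilde\mu(x)\le C .
\end{equation}
By Lemma \ref{lower}, every $u\in\cS(\tau\mu_j)$ satisfies
\begin{equation}\label{c0}
u\ge c_0>0 .
\end{equation}

Let $U_q$ be the Fowler solution of $u$ at $q$. Let $s_q$ be the largest radius $r\le\rho_q$ at which $r^aU_q(r)$ equals the necksize. We call $\mathcal C_q=\pi_q(B_{s_q})$ the \emph{core}, and put $\mathcal D=\Sn\setminus\bigcup_q\mathcal C_q$. At $r=s_q$ we have $v'=0$. So \eqref{mass} and \eqref{struct} give
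\begin{equation}\label{core}
s_q^{n-2}\le\frac{CP_q}{U_q(s_q)^2},\qquad\int_{\mathcal C_q}u^p\le\frac{CP_q}{U_q(s_q)} .
\end{equation}
By \eqref{c0} both right-hand sides are at most $CP_q$. Since $\theta>n-2$, it follows that $\max_qs_q/\rho_q\to0$. The next lemma excludes any concentration outside the cores.

\begin{lem}\label{upper}
There are $C$ and $j_0$ such that $u\le C$ in $\mathcal D$ for all $j\ge j_0$, $\tau\in[1,T]$ and $u\in\cS(\tau\mu_j)$.
\end{lem}

\begin{proof}
\emph{Step 1: removing the cores.} Write $u=Y+Z$, where $Y=G(u^p\chi_{\mathcal D})$ and $Z$ is the potential of the cores. Let $x\in\mathcal D$. By \eqref{core} and \eqref{sum}, the cores with $x\notin\mathcal B_q$ contribute at most $C$ to $Z(x)$. Suppose that $x\in\mathcal B_q$, at radius $r\ge s_q$ in the chart $\pi_q$. By \eqref{struct} and Newton's theorem, the core $\mathcal C_q$ contributes to $Z^q$ at most
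\[
(1+C\kappa)\,m(s_q)\Phi(r)=\frac{1+C\kappa}2\Big(\frac{s_q}r\Big)^{n-2}U_q(s_q)\le\frac{1+C\kappa}2\,U_q(r)\le\frac23\,u^q .
\]
Hence $u\le3Y+C$ in $\mathcal D$, and it suffices to bound $Y$.

\emph{Step 2: blow-up.} Suppose that $\max Y=Y(x_j)=\lambda^{-a}\to\infty$ along a sequence with $j\to\infty$. Since $\Delta Y>0$ in the cores, $x_j\in\mathcal D$. Put $\bar u(\xi)=\lambda^au^{x_j}(\lambda\xi)$, and define $\bar Y$ and $\bar Z$ in the same way. Let $\hat u$ be $0$ on the rescaled cores and $\bar u$ elsewhere. Then
\[
\bar Y\le\bar Y(0)=1,\qquad-\Delta\bar Y=\hat u^p,\qquad0\le\hat u\le4 .
\]
A subsequence of $\bar Y$ converges in $C^1_{loc}(\R^n)$ to a positive superharmonic function $Y_\infty$.

Fix $R>0$, and let $I_R$ be the set of $q$ for which $\mathcal B_q$ meets $\pi_{x_j}(B_{\lambda R})$. On this ball $u\ge Y\ge c_R\lambda^{-a}$. As $x_j\notin\mathcal C_q$, the ball meets $\mathcal B_q\setminus\mathcal C_q$ for every $q\in I_R$. Since $U_q$ decreases, $U_q(s_q)\ge c_R\lambda^{-a}$, and \eqref{core} gives
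\begin{equation}\label{rescaled}
(s_q/\lambda)^{n-2}\le C_RP_q,\qquad\lambda^{-a}\int_{\mathcal C_q}u^p\le C_RP_q\qquad(q\in I_R).
\end{equation}
By \eqref{count}, $\sum_{I_R}P_q\to0$. So the volume of the rescaled cores in $B_R$ tends to zero, and
\[
\|\bar Z\|_{L^1(B_R)}\le C_R\Big(\lambda^a+\sum_{I_R}P_q\Big)\to0 .
\]
Thus $\hat u\to Y_\infty$ in $L^r_{loc}$ for all $r<\infty$, and $-\Delta Y_\infty=Y_\infty^p$ in $\R^n$. By \cite{CGS}, $Y_\infty=(1+|\xi|^2/l_0^2)^{-a}$ with $l_0=\sqrt{n(n-2)}$.

\emph{Step 3: reflection.} The function $\xi\cdot\nabla Y_\infty+aY_\infty$ solves the linearized equation, is positive in $B_{l_0}$, and vanishes on its boundary. So there are radii $l\to l_0$ for which the first Dirichlet eigenvalue of $-\Delta-p\hat u^{p-1}$ in $B_l$ is zero. Let $\psi>0$ be the eigenfunction with maximum $1$. By elliptic estimates and the Harnack inequality, $\psi\ge c$ in $B_1$.

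Apply \eqref{identity} to $\bar u$ in $B_l$. By \eqref{c0}, $\bar u\ge c_0\lambda^a\zeta(\lambda\xi)$, so $\bar u^*\ge c\lambda^{-a}$ in $B_\lambda$. There $\cR(\bar u^*,\hat u)\ge\frac12(\bar u^*)^p$. The left-hand side of \eqref{identity} is therefore at least $c\lambda^{n-ap}=c\lambda^a$. On the right-hand side, $\cR(\bar u,\hat u)$ equals $\bar u^p$ on the cores and $0$ elsewhere. By \eqref{rescaled},
\[
\lambda^a\le C\sum\big\{P_q:\ \mathcal C_q\text{ meets }\pi_{x_j}(B_{\lambda l})\big\}.
\]
By \eqref{count}, all the terms but one add up to at most $C\lambda^\theta=o(\lambda^a)$. So there is a point $q$ whose core meets this ball and for which
\begin{equation}\label{one}
\lambda^a\le CP_q\le C\rho_q^\theta .
\end{equation}

\emph{Step 4: contradiction.} By \eqref{rescaled} and \eqref{one}, $s_q\ll\lambda\ll\rho_q$, and $q$ is within $C\lambda$ of $x_j$. Hence $\lambda^aU_q(\lambda)\ge c$. By the definition of $s_q$, the function $r^aU_q(r)$ has no minimum point in $[\lambda,\rho_q]$. Lemma \ref{fowler} then gives $\rho_q^aU_q(\rho_q)\le C(\lambda/\rho_q)^a$. By \eqref{one}, $U_q(\rho_q)\le C\rho_q^{\theta-n+2}\to0$. This contradicts \eqref{c0} and \eqref{struct}.
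\end{proof}

We now turn the problem into a fixed point equation in $X$. Let
\[
O_R=\{\varphi\in X:\ \min\varphi>1/R,\ \|\varphi\|_X<R\}.
\]
For $\varphi\in\overline O_R$ and $q\in\Gamma_j$, set
\[
g(x)=\rho_q^a\varphi^q(\rho_qx)\quad(|x|=1),\qquad c=\rho_q^a\zeta(\rho_q)\varphi(q).
\]
The ratios $c^{p+1}/P_q$, $P_q/c^2$ and $\|g-c\|_\infty/c$ are at most $C_R\rho_q^{n-\theta}$, $C_R\rho_q^{2\gamma}$ and $C_R\rho_q^\gamma$. So \eqref{small} holds with $\eta\to0$ as $j\to\infty$. Let $E_j\varphi$ be the function equal to $\varphi$ outside the balls $\mathcal B_q$ and given in each of them by $u[g]$, scaled back.

Let $\nu_q[\varphi]$ be the balayage of $(E_j\varphi)^p\chi_{\mathcal B_q}$ onto $\partial\mathcal B_q$. This is the measure on $\partial\mathcal B_q$ with the same potential outside $\mathcal B_q$. Its total mass is $\rho_q^a\zeta(\rho_q)\int_{B_1}u[g]^p$. The Poisson kernel, Lemma \ref{inner} and $\rho_q^n\le CP_q$ give
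\begin{equation}\label{bal}
0\le\nu_q[\varphi]\le C_RP_q\,\omega_q,\qquad\nu_q[\varphi](\Sn)=(1+o(1))\frac{P_q}{\varphi(q)} .
\end{equation}
Define
\[
\cT_{j,\tau}\varphi=G\Big(\varphi^p\chi_{\Sn\setminus\bigcup\mathcal B_q}+\sum_q\nu_q[\varphi]\Big),\qquad\cT_\tau\varphi=G\Big(\varphi^p+\frac{\tau\mu}\varphi\Big).
\]
By (M) and Lemma \ref{inner}, these maps are continuous from $[1,T]\times\overline O_R$ to $X$ and uniformly bounded in $C^{2\gamma}$. In particular they are compact.

\begin{lem}\label{reduction}
There is $R_*$ such that the following hold for each $R\ge R_*$.
\begin{itemize}
\item[(a)] For large $j$ and all $\tau\in[1,T]$, $E_j$ is a bijection from the fixed points of $\cT_{j,\tau}$ in $\overline O_R$ onto $\cS(\tau\mu_j)$. All these fixed points lie in $O_{R_*}$.
\item[(b)] $\cT_{j,\tau}\to\cT_\tau$ uniformly on $[1,T]\times\overline O_R$.
\item[(c)] Let $\varphi_*\in O_R$. The Lipschitz constant of $\cT_{j,1}-\cT_1'(\varphi_*)$ on the ball $\|\varphi-\varphi_*\|_X\le\delta$ tends to zero as $\delta\to0$ and $j\to\infty$.
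\end{itemize}
\end{lem}

\begin{proof}
(a) Let $\varphi$ be a fixed point and $u=E_j\varphi$. Outside the balls, $G(u^p)=\varphi=u$. In each ball, $u-G(u^p)$ is $L$-harmonic with zero boundary values. So $u=G(u^p)$ and $u\in\cS(\tau\mu_j)$. The function $\varphi$ is recovered from $u$ by $L$-harmonic replacement in the balls, so $E_j$ is injective on fixed points.

Conversely, let $u\in\cS(\tau\mu_j)$ and let $\varphi$ be its replacement. By Lemma \ref{upper} and \eqref{core}, $\int_{\mathcal B_q}u^p\le CP_q$, and the balayage of $u^p\chi_{\mathcal B_q}$ is at most $CP_q\omega_q$. By (M) and \eqref{c0}, $\varphi\in O_{R_*}$ for some $R_*$ independent of $j$, $\tau$ and $u$. For the Fowler solution $U_q$ we have $m(\rho_q)\Phi(\rho_q)\le C\rho_q^{2\gamma}\to0$. So $v'<0$ at the radius $\rho_q$, by \eqref{mass}. By Lemma \ref{structure}, $\rho_q^au^q(\rho_q\cdot)$ satisfies the second condition in \eqref{class} with $C\kappa+o(1)$ in place of $\eta_1$, where $C=C(n)$. As $\kappa$ is small, the uniqueness in Lemma \ref{inner} gives $u=E_j\varphi$. Hence $\varphi$ is a fixed point.

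(b) Take $\varphi_j\in\overline O_R$ and $\tau_j\in[1,T]$. Along a subsequence, $\varphi_j\to\varphi$ uniformly and $\tau_j\to\tau$. By \eqref{radii} and \eqref{bal}, the measures defining $\cT_{j,\tau_j}\varphi_j$ and $\cT_{\tau_j}\varphi_j$ both converge weakly to $\varphi^p+\tau\mu/\varphi$. Now apply (M).

(c) Let $\varphi_j\ne\varphi_j'$ both tend to $\varphi_*$ in $X$. Put $d_j=\|\varphi_j-\varphi_j'\|_X$ and $\psi_j=(\varphi_j-\varphi_j')/d_j$. Along a subsequence, $\psi_j\to\psi$ uniformly. We use \eqref{inner2} and \eqref{inner3} with $c=\rho_q^a\zeta(\rho_q)\varphi_*(q)$ and $d=\rho_q^a\zeta(\rho_q)d_j\psi_j(q)$. They show that $(\nu_q[\varphi_j]-\nu_q[\varphi_j'])/d_j$ is bounded in absolute value by $CP_q\omega_q$ and has total mass
\[
-P_q\,\frac{\psi_j(q)}{\varphi_*(q)^2}+o(1)P_q,
\]
uniformly in $q$. By (M), both $(\cT_{j,1}\varphi_j-\cT_{j,1}\varphi_j')/d_j$ and $\cT_1'(\varphi_*)\psi_j$ converge in $X$ to $G(p\varphi_*^{p-1}\psi-\varphi_*^{-2}\psi\mu)$.
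\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For small $\delta>0$, the function $u=\delta(1+G\mu)$ satisfies $Lu\ge u^p+\delta^2\mu/u$. So $\tau^*>0$. If $Lu\ge u^p+\tau\mu/u$, then integration and H\"older's inequality bound the mass of the measure $Lu$ by a constant. So $\tau\int d\mu/u\le C$ and $\int u\,d\mu=\int G\mu\,d(Lu)\le C$. By the Cauchy--Schwarz inequality $\tau\mu(\Sn)^2\le C$, and $\tau^*<\infty$.

\emph{Step 1: convergence.} By Lemma \ref{reduction}(a), $u_j=E_j\varphi_j$ with $\varphi_j\in O_{R_*}$ bounded in $C^{2\gamma}$. A subsequence converges in $X$, and by (b) its limit solves \eqref{limit}. The $u_j$ are bounded in $L^p$, and they equal $\varphi_j$ outside a set whose volume tends to zero. So they have the same limit in $L^1$. This proves (i), and hence the nonexistence statement in (ii).

\emph{Step 2: two solutions.} Let $\tau^*>1$ and choose $T>\tau^*$. By Step 1, applied to $T\mu_j$, the set $\cS(T\mu_j)$ is empty for large $j$. By Lemma \ref{reduction}(a) and the homotopy invariance of the Leray--Schauder degree, for each $R\ge R_*$ and large $j$,
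\begin{equation}\label{deg0}
\deg(I-\cT_{j,1},O_R,0)=0 .
\end{equation}
Let $\bar u$ be a supersolution for some $\tau_0>1$. On $O'=O_R\cap\{\varphi<\bar u\}$ consider
\[
H_s\varphi=(1-s)\cT_1\varphi+s\,G(\mu/\bar u),\qquad0\le s\le1 .
\]
A fixed point $\varphi\in\overline{O'}$ satisfies $G(\mu/\bar u)\le\varphi\le\bar u$. By (M), it lies in $O_R$ if $R$ is large. Moreover
\[
L(\bar u-\varphi)\ge\Big(\frac{\tau_0}{\bar u}-\frac1\varphi\Big)\mu,
\]
and the right-hand side is nonnegative near any point where $\varphi=\bar u$. By the strong maximum principle, the contact set is open. It is also closed, and it is not the whole sphere, because $\tau_0>1$ and $\mu\ne0$. So it is empty, and $H_s$ has no fixed point on $\partial O'$.

The map $H_1$ is constant, with value in $O'$. Hence $\deg(I-\cT_1,O',0)=1$. By (b), the same holds for $\cT_{j,1}$ when $j$ is large. Together with \eqref{deg0}, this gives one fixed point in $O'$ and another outside $\overline{O'}$. This proves (ii).

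\emph{Step 3: exact count.} Let $\varphi_*$ be a nondegenerate solution of \eqref{limit}. By (M), $\varphi_*\in X$, and $A=I-\cT_1'(\varphi_*)$ is invertible by the Fredholm alternative. By (b) and (c), the map
\[
\varphi\mapsto\varphi-A^{-1}(\varphi-\cT_{j,1}\varphi)
\]
is a contraction of a fixed small ball around $\varphi_*$ for all large $j$. So $\cT_{j,1}$ has exactly one fixed point in that ball, and it converges to $\varphi_*$. This is the first assertion of (iii). It also shows that $\varphi_*\in\overline O_{R_*}$.

If all solutions of \eqref{limit} are nondegenerate, they thus form a compact and discrete subset of $X$, that is, a finite set. By Step 1, for large $j$ every fixed point of $\cT_{j,1}$ lies in one of the corresponding balls, which we may take disjoint. Lemma \ref{reduction}(a) concludes the proof.
\end{proof}

\section{Proof of Theorems \ref{main2} and \ref{main3} and of Corollary \ref{dense}}

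\begin{proof}[Proof of Theorem \ref{main2}]
Let $P_N$ be the invariant \eqref{poho} of the necksize $\eps_N$. It is comparable to $\eps_N^2$. Apply Lemma \ref{lower} with all $h_q$ equal to a small multiple of $N^{-1/n}$. Then $\|G\tilde\mu\|_\infty\le CNP_N$, so a solution can exist only if $NP_N\le C$. This settles the case $\ell=\infty$.

If $\ell<\infty$, the measures $P_N\sum_{q\in\Gamma_N}\delta_q$ satisfy $(h_\mu)$ with $\theta=n$. By \eqref{poho}, their limit has the constant density $f=a^{n-1}\ell/\ell^*$. Brezis and Li \cite{BL} proved that a positive solution of $Lu=F(u)$ on $\Sn$ is constant if $F$ is smooth on $(0,\infty)$ and $s^{-p}F(s)$ is decreasing. This applies to $F(s)=s^p+f/s$. So the solutions of \eqref{limit} are the constants $s>0$ with
\[
a(a+1)s^2-s^{p+1}=f .
\]
The left-hand side increases up to $s=a^a$, where it equals $a^{n-1}$, and then decreases. There are two roots if $\ell<\ell^*$, and none if $\ell>\ell^*$. At a root the linearized operator is
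\[
-\Delta_{\Sn}-(p+1)(s^{p-1}-a^2).
\]
If $\ell<\ell^*$, then $s^{p-1}\ne a^2$. Also $(p+1)(s^{p-1}-a^2)<(p+1)a=n$, and $n$ is the first positive eigenvalue of $-\Delta_{\Sn}$. So both roots are nondegenerate, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Suppose that for infinitely many $j$ there are $u\ne u'$ in $\cS(\mu_j)$ with the same pairs $(U,b)$. They have the same cores. Their difference $w$ solves $Lw=Ww$, with $0\le W\le p\max\{u,u'\}^{p-1}$. By \eqref{struct}, $w^q=O(|x|^\beta)$ at each $q\in\Gamma_j$. So $w\in C^1(\Sn)$, and $w$ and $\nabla w$ vanish on $\Gamma_j$. Normalize $\|w\|_{C^1}=1$. Since $\kappa$ is small, \eqref{perturbed} applies in $B_{\rho_q}$ and gives
\[
|w^q(x)|\le C\rho_q(|x|/\rho_q)^\beta .
\]
Let $z_q=G(Ww\chi_{\mathcal C_q})$. In the core, $|Ww|\le C\rho_q^{1-\beta}|x|^{\beta-2}$. Hence $\|z_q\|_{C^1}\le C(s_q/\rho_q)^{\beta-1}$. By \eqref{c0} and \eqref{core}, we also have $\int_{\mathcal C_q}|Ww|\le Cs_qP_q$, so
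\[
|z_q(x)|+|\nabla z_q(x)|\le C\frac{s_q}{\rho_q}P_q\,G(x,q)\qquad\text{for }x\notin\mathcal B_q .
\]
By \eqref{sum}, $\sum_qz_q\to0$ in $C^1$. Thus $w=G(Ww\chi_{\mathcal D})+o(1)$ in $C^1$, and $W\chi_{\mathcal D}$ is bounded by Lemma \ref{upper}.

A subsequence therefore converges in $C^1$ to a function $w_\infty\not\equiv0$ with $|Lw_\infty|\le C|w_\infty|$. Both $w_\infty$ and its gradient vanish on the support of $\mu$. By \cite{CF}, a nontrivial solution of such an inequality vanishes together with its gradient only on a set of Hausdorff dimension at most $n-2$. But $\mu(B)\le Kr^\theta$ forces the support of $\mu$ to have dimension at least $\theta>n-2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
Solutions to \eqref{problem} satisfy $Lu=u^p$ on the whole sphere, so necessity follows from Fatou's lemma.

Conversely, let $Lu\ge u^p$. If $u\equiv0$, approximate it by small positive constants. Otherwise, average it over rotations close to the identity and use Jensen's inequality. In both cases we may assume that $u$ is smooth and positive. For $0<s<1$, the function $su$ solves \eqref{limit} for the measure $\mu$ with the smooth positive density $su\,(sLu-s^pu^p)$. The linearized operator is
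\[
L+\frac{Lu}u-(p+1)s^{p-1}u^{p-1}.
\]
It is invertible for all but finitely many $s\in(0,1)$.

Let $\Gamma_j$ be a maximal $1/j$-separated set, and give each of its points the $\mu$-mass of its Voronoi cell. These measures satisfy $(h_\mu)$ with $\theta=n$. By Theorem \ref{main}(iii), $su$ is an $L^1$ limit of solutions to \eqref{problem} for all $s<1$ close to $1$. It remains to let $s\to1$.
\end{proof}

\end{document}
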